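\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,url}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\minpts}{\textsf{minPts}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}

\title{Exact Parallel DBSCAN in Three Dimensions\\ in Almost Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact Euclidean DBSCAN takes $O(n\log n)$ work in the plane. In three
dimensions the best known bounds are $O(n^{4/3})$ work sequentially and
$O((n\log n)^{4/3})$ work with polylogarithmic depth, and the exponent $4/3$
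has been believed to be optimal. This paper shows that the optimal exponent is
$1$. For constant $\minpts$ and every constant $\delta>0$, we compute exact
DBSCAN in $\R^3$ in $O(n^{1+\delta})$ work and $O(\log^2 n)$ depth with high
probability, for arbitrary real coordinates. The main ingredient is a data
structure that decides in $O(n^\delta)$ work whether a unit ball contains an
input point, after $O(n^{1+\delta})$ preprocessing work. As consequences,
bichromatic closest pairs and Euclidean minimum spanning trees in $\R^3$ can be
computed in $O(n^{1+\delta})$ expected time, and a $K_{k,k}$-free incidence
graph of $n$ points and $n$ unit balls in $\R^3$ has $O(n^{1+\delta})$ edges for
fixed $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}

DBSCAN, due to Ester et al.~\cite{Ester}, clusters a point set by linking
nearby points that lie in dense regions. It is a standard tool for spatial
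data, much of which is three-dimensional. In the plane, and with the density
threshold $\minpts$ held constant, the exact clustering can be found in
$O(n\log n)$ work~\cite{Gunawan,BGR}.

In three dimensions the known algorithms are polynomially slower. Gan and
Tao~\cite{GanTao} reduce the problem to bichromatic closest pairs (BCP), and
obtain $O((n\log n)^{4/3})$ expected work from the BCP algorithm of Agarwal et
al.~\cite{AESW}. Wang, Gu, and Shun~\cite{WGS} achieve the same work with
polylogarithmic depth. Chan and Zheng~\cite{ChanZheng} later solved BCP in
$O(n^{4/3})$ expected time, which removes the logarithmic factor from the
sequential bound. To our knowledge, the exponent has not been improved since the
work of Agarwal et al.\ in 1991.

There has also been reason to think that it could not be. The
\defn{unit-spherical emptiness checking (USEC)} problem asks whether any of $n$
unit balls contains any of $n$ points. USEC in $\R^3$ is one of a family of
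problems believed to require about $n^{4/3}$ time~\cite{Erickson}, and Gan and
Tao show that DBSCAN is at least as hard~\cite{GanTao}. This is their main
argument for turning to approximation.

This paper solves both problems in $O(n^{1+\delta})$ work for every constant
$\delta>0$, and so refutes the conjectured lower bound in three dimensions. Our
DBSCAN algorithm is exact, has $O(\log^2n)$ depth, and makes no assumption on
the distribution, spread, or bit length of the input.

Earlier algorithms treat a unit ball as a halfspace in $\R^4$, which discards
the fact that all radii are equal. It is not obvious how to use this fact,
since a union of unit balls can have quadratic complexity~\cite{BD}. We use it
to rule out one configuration of four points and four balls. The incidences in
this configuration form a forest, and we show that it appears in every
sufficiently dense incidence graph without short cycles. It follows that unit
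balls containing few points cannot meet a point set in many essentially
different ways. We then cover all of them using a small family of subsets, and
recurse on these subsets.

The contributions of this paper are as follows.
\begin{enumerate}[label=(\textbf{\arabic*}),itemsep=0pt,topsep=2pt]
\item A parallel algorithm for exact DBSCAN in $\R^3$ with
$O(n^{1+\delta}+n\cdot\minpts)$ work and $O(\log^2n)$ depth with high
probability (Theorem~\ref{thm:dbscan}).
\item A data structure for unit-ball emptiness queries in $\R^3$ with
$O(n^{1+\delta})$ preprocessing work and $O(n^\delta)$ query work
(Theorem~\ref{thm:ds}).
\item Algorithms with $O(n^{1+\delta})$ expected time for BCP and the Euclidean
minimum spanning tree in $\R^3$ (Theorem~\ref{thm:emst}), and an almost linear
incidence bound that answers the three-dimensional case of a problem of Chan and
Har-Peled~\cite[Problem~6.1]{ChanHP} up to a factor of $n^\delta$
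(Theorem~\ref{thm:zar}).
\end{enumerate}
The results are theoretical, as the constants that depend on $\delta$ are
enormous. We do not improve the known bounds in four or more dimensions.

\section{Preliminaries}\label{sec:prelims}

\myparagraph{DBSCAN Definition}
The input consists of $n$ points in $\R^3$, a radius $\epsilon$, and an integer
$\minpts$. We scale so that $\epsilon=1$. A \defn{core point} has at least
$\minpts$ input points within distance $1$, counting itself. The
\defn{clusters} are the connected components of the graph that joins core points
at distance at most $1$. Every other point is added to each cluster that has a
core point within distance $1$ of it, and is \defn{noise} if there is no such
cluster.

\myparagraph{Computational Model}
We measure \defn{work} (the number of operations) and \defn{depth} (the longest
chain of dependent operations), with unit-cost real arithmetic and comparisons.
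A semialgebraic problem of constant size then takes constant
work~\cite{BPR}. The algebraic numbers that arise have bounded degree and depend
on $O(1)$ input coordinates, so they can be handled symbolically. A bound holds
\defn{with high probability (w.h.p.)} if it fails with probability at most
$n^{-c}$, for any desired constant $c$. We use prefix sums, filtering, and
sorting~\cite{JaJa}, and graph connectivity~\cite{Gazit}. Each takes
$O(n\log n)$ work and $O(\log n)$ depth w.h.p.

\myparagraph{Geometric Primitives}
A hyperplane \defn{crosses} a set if it meets the set without containing it. We
rely on three classical results.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item The \defn{partition theorem}~\cite{Matousek}. For $2\le s<a$, any $a$
points in $\R^4$ can be divided into classes with sizes in $[s,2s)$, each
enclosed in a relatively open simplex (of any dimension, possibly unbounded), so
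that every hyperplane crosses $O((a/s)^{3/4})$ of the simplices.
\item The \defn{sphere separator theorem}~\cite{MTTV}. Given $m$ balls in $\R^3$
with no point in more than $\kappa$ of them, some sphere meets
$O(\kappa^{1/3}m^{2/3})$ of the balls and has at most $4m/5$ of them strictly on
each side. We allow closed balls of radius zero, since a finite family of closed
balls can be inflated slightly without creating new intersections.
\item \defn{Nets and approximations}~\cite{HW,VC}. Every finite $X\subset\R^3$
has a subset of size $O(K\log K)$ that meets each open ball containing more than
$|X|/K$ points of $X$. For ranges of bounded VC-dimension and any fixed error, a
large enough constant-size random sample estimates the fraction of points in
every range to within that error, with probability at least $1/2$.
\end{itemize}

\myparagraph{Sites}
A \defn{site} is a pair $v=(p,\rho)$ with \defn{center} $p\in\R^3$ and
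\defn{weight} $\rho\ge0$. For $q\in\R^3$ let
\[ F(v,q)=|p-q|^2-\rho-1 . \]
The site $v$ \defn{covers} $q$ if $F(v,q)\le0$. An input point is a site of
weight zero, and it covers the points within distance $1$ of it. The
\defn{halo} of $v$ is the closed ball with center $p$ and radius $\sqrt\rho$. A
site is \defn{bounded} if $p\in[-1,1]^3$ and $\rho\le3$.

We identify $v$ with its \defn{lift} $(p,|p|^2-\rho)\in\R^4$. Sites are then the
points on or below the paraboloid $\{(p,|p|^2)\}$. For fixed $q$, both $F(v,q)$
and
\[ h_q(v)=|p-q|^2-\rho \]
are affine functions of the lift, and $q$ is in the halo of $v$ exactly when
$h_q(v)\le 0$.

Given a set $V$ of sites, the \defn{trace} of $q$ is the set of sites in $V$
that cover $q$. There are $O(|V|^3)$ different traces, because they correspond
to faces in an arrangement of $|V|$ spheres.

\section{DBSCAN Algorithm Overview}\label{sec:overview}

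Algorithm~\ref{alg:dbscan} has the cell-based structure used
in~\cite{Gunawan,BGR,GanTao,WGS}. Only Lines 3 and 4 are new.

\begin{algorithm}[t]
\caption{DBSCAN in $\R^3$}\label{alg:dbscan}
\begin{algorithmic}[1]
\State Divide the points into cells.
\State Mark the core points.
\State For each cell, build an emptiness structure on its core points.
\State Query each core point in each neighboring cell, and join the two cells if
the answer is yes.
\State Label the core points by the connected components of the resulting graph.
\State Add the remaining points to their clusters.
\end{algorithmic}
\end{algorithm}

\myparagraph{Cell Computation}
We sort the points along each axis and cut them greedily into strips, starting a
new strip at the first point that is more than $1/2$ beyond the start of the
current one. This is parallelized by pointer jumping, as in~\cite{WGS}. A
\defn{cell} is a nonempty set of points with the same three strip indices, and
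has diameter less than $1$. Two cells are \defn{neighbors} if their indices
differ by at most $2$ on each axis. Points within distance $1$ lie in the same
cell or in neighboring cells.

\myparagraph{Mark Core and Cluster Border}
In a cell with at least $\minpts$ points, all points are core points. Each point
of a smaller cell is compared with all points in its own and the neighboring
cells. The same comparisons determine the clusters of the non-core points on
Line~6.

\myparagraph{Cluster Core}
The core points of one cell belong to one cluster. It therefore suffices to
decide, for each pair of neighboring cells, whether they have core points within
distance $1$. The next section gives the data structure that does this.

\section{Unit-Ball Emptiness Queries}\label{sec:ds}

Given distinct points in $[-1,1]^3$, we build a tree that decides whether any of
them is within distance $1$ of a query point $q$. Fix a small constant
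$\alpha>0$ and a constant $t$ that is large in terms of $\alpha$. Each node holds
a subset $P$ of the points, and we write $m=|P|$. The node is a leaf if $m$ is
below a constant threshold that is large in terms of $t$. We now describe an
internal node.

\subsection{Computing the Sites}\label{sec:sites}

Draw a random subset of $P$ whose size $a$ is a large constant multiple of $t$,
and apply the partition theorem to its lift with $s=a/t$. This gives between
$t/2$ and $t$ simplices. Shrink the $i$'th simplex to a compact convex polytope
$\Delta_i\subset[-1,1]^3\times[0,3]$ with $O(1)$ vertices that still contains
the $i$'th class of sample points. Every hyperplane crosses $O(t^{3/4})$ of
these polytopes. Choose one sample point from each class as its
\defn{representative}.

The \defn{signature} of a point of $P$ is the set of polytopes containing its
lift. We distribute the points of each signature among sets $P_i$, in the
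proportions in which the sample points with that signature are distributed among
the classes. Points whose signature does not occur in the sample form a leftover
set $P_0$. For $i\ge1$, the lift of $P_i$ lies in $\Delta_i$. With probability at
least $1/2$, the sample estimates the frequency of every signature to within
$2^{-t}/t$. In that case $|P_0|\le m/t$, and $|P_i|\le 3m/t+2^t\le 4m/t$ after
rounding. If some set has more than $4m/t$ points, we draw a new sample.

Let $V_i$ consist of the vertices of $\Delta_i$ on or below the paraboloid,
together with the points where edges of $\Delta_i$ meet the paraboloid. These are
$O(1)$ bounded sites. Let $V$ be the disjoint union of the sets $V_i$.

\begin{lemma}\label{lem:sites}
The set $V$ has $\Theta(t)$ sites, and the following hold for all $q\in\R^3$.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item If $i\ge1$ and a point of $P_i$ is within distance $1$ of $q$, then a site
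of $V_i$ covers $q$.
\item If no representative is within distance $1$ of $q$, then the trace of $q$
has size $O(t^{3/4})$.
\item The point $q$ lies in $O(t^{3/4})$ halos.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be a point whose lift lies in $\Delta_i$. The polytope
$\Delta_i\cap\{h_p\le0\}$ contains this lift and lies on or below the paraboloid.
Its vertices lie on edges of $\Delta_i$, and hence in the convex hull of $V_i$.
So the lift of $p$ is in the convex hull of $V_i$. This shows that $V_i$ is
nonempty, and gives (a) because $F(\cdot,q)$ is affine.

In (b), $F(\cdot,q)$ is positive at some point of every $\Delta_i$. If a site of
$V_i$ covers $q$, then the hyperplane $F(\cdot,q)=0$ crosses $\Delta_i$. For (c),
each $\Delta_i$ contains the lifts of two distinct sample points, so $h_q$ is
positive somewhere on it. The same argument applies to the hyperplane $h_q=0$.
\end{proof}

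\myparagraph{Parallelization}
The polytopes and sites depend only on the sample, and take constant work to
compute. The points are distributed using a constant number of filters and
prefix sums. One trial takes $O(m)$ work and $O(\log m)$ depth.

\subsection{Computing the Children}\label{sec:children}

A standard partition tree would recurse on each $P_i$, and a query would visit
about $t^{3/4}$ children. We instead recurse on overlapping unions of these
sets, chosen according to the following lemma. We prove it in
Section~\ref{sec:containers}.

\begin{lemma}\label{lem:containers}
Let $\alpha>0$, and let $r$ be large enough in terms of $\alpha$. Let $V$ be a
set of $r$ bounded sites such that no point lies in more than $r^{4/5}$ halos.
Then there is a family of subsets of $V$, called \defn{containers}, such that
each container has at most $r^{49/50}$ sites, their sizes sum to at most
$r^{1+\alpha}$, and every trace of size at most $r^{4/5}$ lies in a union of at
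most $r^\alpha$ containers.
\end{lemma}

By Lemma~\ref{lem:sites}(c), our set $V$ satisfies the hypothesis. Since $V$ has
constant size, we can list its traces and find the containers by exhaustive
search in constant work. We store a cover for each trace of size at most
$r^{4/5}$. For each container we create a child, which holds the union of the
sets $P_i$ such that $V_i$ meets the container. One more child holds $P_0$. All
children are built in parallel.

\subsection{Answering a Query}\label{sec:query}

At a leaf we test all points. At an internal node we first test the
representatives, and answer yes if one is within distance $1$ of $q$. Otherwise
the trace of $q$ has size at most $r^{4/5}$, by Lemma~\ref{lem:sites}(b). We look
up its cover, and recurse in parallel on the children of those containers and on
$P_0$. By Lemma~\ref{lem:sites}(a), every point of $P$ within distance $1$ of $q$
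belongs to one of these children, so the answer is correct.

\section{Analysis}\label{sec:analysis}

Sections~\ref{sec:chains}--\ref{sec:containers} prove
Lemma~\ref{lem:containers}. Section~\ref{sec:work} derives the work and depth
bounds, and Section~\ref{sec:other} gives further consequences.

\subsection{Chains and a Forbidden Configuration}\label{sec:chains}

Let $\Lambda\ge100$ be a large absolute constant. A sequence of nonempty sets in
$\R^3$ is a \defn{chain} with \defn{apex} $z$ and unit \defn{direction} $\theta$
if the following hold. For every point $y$ of these sets, $y-z$ is nonzero and
makes an angle of at most $1/\Lambda$ with $\theta$. Moreover,
$|y'-z|\ge\Lambda|y-z|$ whenever $y'$ is in a later set than $y$. We also apply
the term to sequences of single points.

The first lemma cuts a point set into small parts among which chains are
unavoidable. It is important that $C$ does not depend on $K$. The proof is in
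Appendix~\ref{app:parts}.

\begin{lemma}\label{lem:parts}
There is a constant $C$ such that for every $K\ge2$ there is a $Q$ with the
following property. Every finite $X\subset\R^3$ has a partition into at most $Q$
parts, each a single point or of size at most $|X|/K$, such that any $C$ parts
include five that form a chain with apex in $X$.
\end{lemma}

The second lemma is where we use that the radii are (nearly) equal. The proof is
in Appendix~\ref{app:forbidden}.

\begin{lemma}\label{lem:forbidden}
If $\Lambda$ is large enough, then there are no sites $v_i=(p_i,\rho_i)$, points
$q_j$ (for $0\le i,j\le3$), and point $p_*$ satisfying all of the following.
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item $p_0,p_1,p_2,p_*,p_3$ is a chain with apex $z$, and $q_0,q_1,q_2,q_3$ is a
chain with apex $z'$, where $|p_3-z|\le1/\Lambda$ and $|q_3-z'|\le1/\Lambda$.
\item $\rho_1\le4|p_1-z|^2$ and $\rho_3\le|p_3-p_*|^2$.
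\item The values $F(v_i,q_j)$ have the signs below, where $-$ means at most zero,
$+$ means positive, and a dot means unrestricted.
\[
\begin{array}{c|cccc}
 &q_0&q_1&q_2&q_3\\ \hline
v_0&+&-&\cdot&+\\
v_1&-&+&+&-\\
v_2&\cdot&+&-&+\\
v_3&+&-&+&-
\end{array}
\]
\end{enumerate}
\end{lemma}

The minus signs form the path $v_0q_1v_3q_3v_1q_0$ and the separate edge
$v_2q_2$. For intuition, take two unit circles in perpendicular planes, each
passing through the center of the other. Points at small angles $s$ and $t$ from
these centers have $F=2(1-\cos s)(1-\cos t)\approx s^2t^2/2$. Thus a second
difference in both arguments is positive, and it grows with the spacing of the
points. The signs in (iii) would force a widely spaced second difference to be
smaller than a narrowly spaced one.

\subsection{Clean Graphs Are Sparse}\label{sec:clean}

Consider a bipartite graph with bounded sites on one side (repetitions allowed)
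and distinct points on the other. We call it \defn{clean} if
\begin{enumerate}[label=(C\arabic*),itemsep=0pt,topsep=2pt,leftmargin=3em]
\item $v$ covers $q$ whenever $vq$ is an edge;
\item $v$ does not cover $q$ whenever they are joined by a simple path with $3$
or $5$ edges; and
\item any two site vertices with a common neighbor have disjoint halos.
\end{enumerate}

\begin{lemma}\label{lem:clean}
For every $\eta>0$ and all large enough $n$, a clean graph with $n$ vertices has
at most $n^{1+\eta}$ edges.
\end{lemma}

\begin{proof}
Suppose that a clean graph has more edges. We will find the configuration of
Lemma~\ref{lem:forbidden}. Take $C$ from Lemma~\ref{lem:parts}, let
$K=\lceil C^{4/\eta}\rceil$, and take the corresponding $Q$. Choose $c\in(0,1)$
with $Q^{2c}\le K^{\eta/4}$, and let $\gamma=c/(10Q)$. None of these depends on
$n$. Let $L=\lceil\log_Kn\rceil$.

\myparagraph{Two Trees}
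All covered points lie in $[-3,3]^3$. Hence there are two cubes of diameter
$1/\Lambda$ such that a constant fraction of the edges join sites centered in the
first to points in the second. Let $G_1$ be this subgraph. Applying
Lemma~\ref{lem:parts} recursively to the set of centers, and separately to the
set of points, gives a \defn{site tree} and a \defn{point tree}. Both have depth
$L$, at most $Q$ children per node, and single locations as leaves. We say that a
site is in a node if its center is. By (C3), the neighbors of a point are in
different leaves.

Discard the at most $n$ edges whose site has degree one in $G_1$. For every other
edge $vq$, consider the largest depth at which the node containing $q$ contains
another $G_1$-neighbor of $v$. Keep only the edges with the most common value $J$
of this depth, and cut the point tree off at depth $J$. There remain
$\Omega(n^{1+\eta}/L)$ edges, so they contain a nonempty subgraph $G$ with minimum
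degree at least $n^{3\eta/4}$. By construction:
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item each leaf of either tree contains at most $Q$ neighbors in $G$ of any
vertex; and
\item each edge $vq$ of $G$ has a \defn{twin}, that is, an edge $vq'$ of $G_1$
with $q'\ne q$ in the same leaf as $q$.
\end{itemize}
From now on neighbors are taken in $G$, and $e$ is its number of edges.

\myparagraph{Rich Depths}
Let $w$ be a vertex, and let $S$ be a node of the opposite tree that contains a
neighbor of $w$. A child of $S$ is \defn{heavy} for $w$ if it contains at least a
$\gamma$ fraction of the neighbors of $w$ in $S$, and \defn{light} otherwise. It
is \defn{terminal} for $w$ if it is the last set in a chain of five heavy
children, with apex in $S$. By Lemma~\ref{lem:parts}, fewer than $C$ children are
heavy but not terminal.

Follow each neighbor of $w$ from the root to its leaf. The total number of steps
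to light children is at most $Q\gamma L\deg w$. Hence at most a tenth of the
neighbors take more than $cL$ light steps. A route with at most $cL$ light steps
and at most $cL$ terminal steps can be encoded by one of $C$ symbols per step,
which either names a heavy non-terminal child or marks an exception, together
with one of $Q$ symbols for each exception. The number of neighbors with such a
route is therefore at most
\[ Q\cdot C^L\cdot Q^{2cL}=O(n^{\eta/2})\le(\deg w)/10 . \]
So at least $4/5$ of the neighbors of $w$ take more than $cL$ terminal steps.

Consider a triple $(vq,i,j)$, where $vq$ is an edge, $i$ is a non-leaf depth of
the site tree, and $j$ is a non-leaf depth of the point tree. Call it \defn{rich}
if the step taken by $v$ from depth $i$ is terminal for $q$, and the step taken
by $q$ from depth $j$ is terminal for $v$. There are at least
$\frac35c^2L^2e$ rich triples.

\myparagraph{Deficient Nodes}
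For a site $v$ and a node $A$ of the site tree, let $N_A(v)$ be the set of
neighbors of $v$ that have a neighbor in $A$. A node $T$ of the point tree is
\defn{deficient} for $(v,A)$ if $T$ meets $N_A(v)$, but some child of $T$ that is
heavy for $v$ does not.

Choose one such child for each deficient node. The chosen children are pairwise
disjoint, since otherwise one of them would contain a deficient node, and would
therefore meet $N_A(v)$. Each of them holds at least a $\gamma$ fraction of the
neighbors of $v$ in its parent. Summed over all nodes that are deficient for
$(v,A)$, the number of neighbors of $v$ in the node is thus at most
$(\deg v)/\gamma$.

Call a triple $(vq,i,j)$ \defn{bad} if the depth-$j$ node containing $q$ is
deficient for $(v,A)$, for some child $A$ of the depth-$i$ node containing $v$,
or if the same holds with the two sides exchanged. For each $v$ there are at most
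$LQ$ relevant nodes $A$, and likewise for each $q$. So there are at most
$2LQe/\gamma$ bad triples. For large $n$ this is less than $\frac35c^2L^2e$, and
some rich triple $(v_3q_3,i,j)$ is not bad.

\myparagraph{Finding the Configuration}
Let $S\ni v_3$ and $T\ni q_3$ be the nodes at depths $i$ and $j$. There is a
chain $A_0,A_1,A_2,A_*,A_3$ of children of $S$, all heavy for $q_3$, with
$v_3\in A_3$. There is also a chain $B_0,B_1,B_2,B_3$ of children of $T$, all
heavy for $v_3$, with $q_3\in B_3$. The apexes $z$ and $z'$ lie in the two cubes.

The point $q_3$ belongs to $N_{A_0}(v_3)$, and $T$ is not deficient for
$(v_3,A_0)$. Hence there is a path $v_3q_1v_0$ with $q_1\in B_1$ and
$v_0\in A_0$. In the same way there is a path $v_3q_2'v_2$ with $q_2'\in B_2$ and
$v_2\in A_2$. Exchanging the sides gives a path $q_3v_1q_0$ with $v_1\in A_1$ and
$q_0\in B_0$. Let $v_2q_2$ be a twin of $v_2q_2'$, so that $q_2\in B_2$.

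These nine vertices are distinct, and the eight edges (including $v_3q_3$) form a
tree in $G_1$. The six minus signs in (iii) are edges of this tree, and follow
from (C1). The pairs $v_0q_3$, $v_1q_1$, $v_2q_1$, $v_2q_3$, $v_3q_0$, and
$v_3q_2$ are at distance $3$ in the tree, and the pairs $v_0q_0$ and $v_1q_2$ are
at distance $5$. So the eight plus signs follow from (C2).

Finally, $q_3$ has neighbors with centers $\tilde p\in A_0$ and $p_*\in A_*$. By
(C3), we have $\rho_1<|p_1-\tilde p|^2\le4|p_1-z|^2$ and $\rho_3<|p_3-p_*|^2$.
Conditions (i)--(iii) all hold, which contradicts Lemma~\ref{lem:forbidden}.
\end{proof}

\subsection{From Sparsity to Containers}\label{sec:containers}

We first show that a few traces approximately cover all of the others. If they
did not, then random sampling would produce a dense clean graph.

\begin{lemma}\label{lem:cover}
Let $\beta>0$, and let $r$ be large enough in terms of $\beta$. Let $V$ be a set
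of at most $r$ bounded sites, divided into \defn{groups} so that sites in
different groups have disjoint halos. For every family $\cT$ of traces and every
$k\ge1$, there is a subfamily $\cS\subseteq\cT$ with $|\cS|\le r^{1+\beta}/k$
such that each $T\in\cT$, apart from at most $k$ of its sites, lies in a union of
at most $r^\beta$ sets that are groups or members of $\cS$.
\end{lemma}

\begin{proof}
We may assume that $k<r$. Let $D=r^{\beta/3}$ and $\vartheta=k/(rD)$. Each trace
$T$ keeps a \defn{residue} $R(T)$, which is initially $T$. The trace is
\defn{active} while $|R(T)|>k$. A set \defn{serves} an active trace if it
contains at least a $1/D$ fraction of the residue.

We repeat the following until no trace is active. If a group serves an active
trace, we subtract the group from its residue. Otherwise, we choose a member of
$\cT$ that serves at least a $\vartheta$ fraction of the active traces, add it to
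$\cS$, and subtract it from the residues of those traces. We show below that such
a member exists.

A trace is served at most $M=\lceil D\ln r\rceil\le r^\beta$ times. Consider the
sum, over the active traces, of $M$ minus the number of times the trace has been
served. It starts at $O(Mr^3)$, and each addition to $\cS$ multiplies it by at
most $1-\vartheta/M$. Hence $|\cS|=O((M/\vartheta)\log r)\le r^{1+\beta}/k$.

Suppose now that there are $a>0$ active traces, that no group serves any of them,
and that every trace serves fewer than $\vartheta a$ of them. An active trace
serves itself, so $\vartheta a>1$. For some $k'\in[k,r)$, at least
$\Omega(a/\log r)$ active traces have residues with sizes in $(k',2k']$. Join two
of these if one serves the other. This graph has average degree below
$2\vartheta a$, so by Tur\'an's theorem it has an independent set of size
$\Omega(rD/(k\log r))$. Let $\Delta=\lfloor D^{1/6}\rfloor$, and take
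$N=\lceil\Delta r/k'\rceil$ traces from this set. Each of their residues meets
every group, and each of the other $N-1$ traces, in fewer than $2k'/D$ sites.
Since every site is in a group, this implies $k'>D/2\ge\Delta$.

For each of the $N$ traces $T$, choose a point with trace $T$ and join it to the
sites of $R(T)$. This graph has at most $2k'N\le4\Delta r$ edges. Split each site
into copies of degree at most $\Delta$, using at most $5r$ copies in all. Then
keep each copy independently with probability $\pi=\Delta/k'$. In expectation, at
least $N\Delta$ edges and at most $5N$ copies survive. Condition (C1) holds, and
we now count the violations of the other two conditions.

A violation of (C3) involves two neighbors of one point that belong to the same
group. The expected number of these is at most
$N\cdot2k'\cdot(2k'/D)\pi^2=4N\Delta^2/D$. A violation of (C2) is a simple path
$v,q,\dots,q'$ with $3$ or $5$ edges, where $v$ lies in the residue for $q$ and
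in the trace of $q'$. Given $q$ and $q'$, there are fewer than $2k'/D$ choices
for $v$. Choosing the path from $q$ to $q'$ first, we see that the expected
number of violations is at most
\[
N\Bigl((2k'\pi\Delta)+(2k'\pi\Delta)^2\Bigr)\frac{2k'\pi}{D}=O(N\Delta^5/D).
\]

Delete one site vertex from each violation. This leaves a clean graph, and
removes $O(N\Delta^6/D)=O(N)$ edges in expectation. The expected number of edges
is at least $N\Delta-O(N)$, and the expected number of vertices is at most $6N$.
So some outcome has $n$ vertices and more than $\Delta n/20$ edges. Here
$\Delta\le n\le r^2$, and hence $\Delta/20\ge n^{\beta/40}$. For large $r$ this
contradicts Lemma~\ref{lem:clean}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:containers}]
Apply the sphere separator theorem to the halos. Set aside those that meet the
sphere, and recurse on each side until at most $r^{9/10}$ remain. A set of
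$m>r^{9/10}$ halos loses $O(r^{4/15}m^{2/3})=O(mr^{-1/30})$ of its members, and
the recursion has $O(\log r)$ levels. Thus the sites set aside form a set $V_0$
of size at most $r^{49/50}$. The rest are divided into groups of size at most
$r^{9/10}$, and halos in different groups are disjoint.

Let $\cT$ consist of the traces of size at most $r^{4/5}$, with $V_0$ removed.
Let $h=\lceil3/\alpha\rceil$, $\beta=1/h^2$, and $k_i=r^{1-i/h}$. For
$i=1,\dots,h$, let $\cS_i$ be the family given by Lemma~\ref{lem:cover} on
$V\setminus V_0$ with $k=k_i$. Our containers are:
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item the set $V_0$, the groups, and the single sites outside $V_0$;
\item the members of $\cS_1$; and
\item for $i\ge2$ and each $X\in\cS_i$, the set of at most $k_{i-1}$ sites of $X$
that are missed by its cover from $\cS_{i-1}$ and the groups.
\end{itemize}
Each container has at most $r^{49/50}$ sites. Their total size is at most
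\[ 2r+\sum_{i=1}^h\frac{r^{1+\beta}}{k_i}\,k_{i-1}
   =2r+hr^{1+\beta+1/h}\le r^{1+\alpha}. \]
By induction on $i$, each member of $\cS_i$ lies in a union of at most
$(r^\beta+1)^{i-1}$ containers. Since $k_h=1$, each member of $\cT$ lies in a
union of at most $(r^\beta+1)^h=O(r^{1/h})$ containers. After adding $V_0$, this
is at most $r^\alpha$.
\end{proof}

\subsection{Work and Depth}\label{sec:work}

\myparagraph{Emptiness Structure}
Consider an internal node with $m$ points. Each site of a container contributes
at most $4m/t$ points to its child, and $r=\Theta(t)$. For large $t$,
Lemma~\ref{lem:containers} therefore shows that each child has at most
$mt^{-1/60}$ points, that the children have at most $t^{2\alpha}m$ points in
total, and that a query visits at most $t^{2\alpha}$ children.

On $n$ points, the height of the tree is thus at most $60\log_tn+1$. The nodes
hold $O(n^{1+120\alpha})$ points in total. A query visits $O(n^{120\alpha})$
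nodes, and does constant work at each. Every trial in Section~\ref{sec:sites}
succeeds with probability at least $1/2$. So w.h.p.\ there are $O(\log n)$ trials
in total along each path from the root, and the construction takes
$O(n^{1+120\alpha}\log n)$ work and $O(\log^2n)$ depth. We set
$\alpha=\delta/200$.

For points that do not lie in $[-1,1]^3$, we remove duplicates, divide them into
cells as in Section~\ref{sec:overview}, and build one translated tree per cell. A
query finds the $O(1)$ relevant cells by binary search. We have proved the
following.

\begin{theorem}\label{thm:ds}
For every constant $\delta>0$, a set of $n$ points in $\R^3$ can be preprocessed
in $O(n^{1+\delta})$ work and $O(\log^2n)$ depth w.h.p., so that one can decide
whether a given closed unit ball contains one of the points in $O(n^\delta)$ work
and $O(\log n)$ depth.
\end{theorem}

In particular, USEC in $\R^3$ takes $O(n^{1+\delta})$ work. Randomness is used
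only to find the partitions in parallel. Sequentially, we can instead apply the
deterministic algorithm of~\cite{Matousek} to all points of a node, which takes
linear time for constant $t$.

\myparagraph{DBSCAN}
Computing the cells and their neighbors takes $O(n\log n)$ work and $O(\log n)$
depth. On Lines 2 and 6, each cell is examined by $O(\minpts)$ points. These
lines therefore take $O(n\cdot\minpts)$ work and $O(\log n)$ depth,
as in~\cite{WGS}. Lines 3 and 4 build structures on disjoint sets of points and
make $O(n)$ queries, so Theorem~\ref{thm:ds} bounds their cost. The graph on
Line~5 has $O(n)$ vertices and edges. Adding up these costs gives our main
theorem.

\begin{theorem}\label{thm:dbscan}
For every constant $\delta>0$, exact Euclidean DBSCAN on $n$ points in $\R^3$ can
be computed in $O(n^{1+\delta}+n\cdot\minpts)$ work and $O(\log^2n)$ depth w.h.p.
In particular, the work is $O(n^{1+\delta})$ for constant $\minpts$.
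\end{theorem}

\subsection{Closest Pairs, Spanning Trees, and Incidences}\label{sec:other}

\myparagraph{Closest Pairs and Spanning Trees}
To find the closest pair between a red set and a blue set, we use a standard
randomized search (compare~\cite{CS}). Keep the smallest red--blue distance $d$
found so far, and stop if $d=0$. Use Theorem~\ref{thm:ds} to find all blue points
that have a red point at distance less than $d$. The strict inequality is
obtained by running the algorithm with radius $d$ minus an infinitesimal. This is
possible because each of its tests has bounded degree. If there is no such blue
point, we are done. Otherwise we pick one at random, and set $d$ to its distance
from the red set. The number of such blue points at least halves in expectation,
so there are $O(\log n)$ rounds in expectation.

Agarwal et al.~\cite{AESW} show that an algorithm for BCP gives one for the
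Euclidean minimum spanning tree, with a polylogarithmic factor more time. After
adjusting $\delta$, we obtain the following.

\begin{theorem}\label{thm:emst}
For every constant $\delta>0$, a bichromatic closest pair and a Euclidean minimum
spanning tree of $n$ points in $\R^3$ can be computed in $O(n^{1+\delta})$
expected time.
\end{theorem}

\myparagraph{Incidences}
Consider $n$ distinct points and $n$ closed unit balls, such that no $k$ balls
contain $k$ common points. Each ball meets $O(1)$ cubes of the unit grid, so we
may treat the cubes separately and assume that the points lie in $[-1,1]^3$.
Regard the points as sites of weight zero, each in its own group. Fix a small
$\beta>0$. The balls with at most $4kn^\beta$ points contribute $O(n^{1+\beta})$
incidences.

For $j\ge2kn^\beta$, apply Lemma~\ref{lem:cover} with parameter $j$ to the traces
of the balls that contain between $2j$ and $4j$ points. Each such ball shares at
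least $j/n^\beta\ge2k$ points with one of at most $n^{1+\beta}/j$ sets, each of
size at most $4j$. Since any $k$ points lie in fewer than $k$ balls, one set is
used in this way by at most
$k\binom{4j}{k}/\binom{\lceil j/n^\beta\rceil}{k}=O(n^{k\beta})$ balls. These
balls therefore contribute $O(n^{1+(k+1)\beta})$ incidences. Summing over
$O(\log n)$ values of $j$ gives our last theorem.

\begin{theorem}\label{thm:zar}
For constants $k$ and $\delta>0$, a $K_{k,k}$-free incidence graph of $n$ points
and $n$ unit balls in $\R^3$ has $O(n^{1+\delta})$ edges.
\end{theorem}

\section{Related Work}\label{sec:related}

Wang, Gu, and Shun~\cite{WGS} give parallel DBSCAN algorithms matching the work
of the sequential algorithms in~\cite{Gunawan,BGR,GanTao}, along with fast
implementations and a survey of earlier parallel work. For $d\ge4$, their exact
algorithm takes $O(n^{2-2/(\lceil d/2\rceil+1)+\delta})$ expected work. For
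$d\ge5$, DBSCAN is at least as hard as Hopcroft's problem on points and
lines~\cite{GanTao}. Our results do not affect that reduction.

Nearest neighbor structures in $\R^3$ answer ball emptiness queries in about
$n/\sqrt s$ time with about $s$ space~\cite{AM}. They allow arbitrary radii,
whereas Theorem~\ref{thm:ds} fixes the radius in advance. Agarwal, Katz, and
Sharir~\cite{AKS} describe the recent state of this area. Chan and
Har-Peled~\cite{ChanHP} prove an $O(k^{2/3}n^{4/3})$ bound in the setting of
Theorem~\ref{thm:zar}, and ask whether a near-linear bound holds.

Several of our steps have precedents. Lemma~\ref{lem:cover} is in the spirit of
the dichotomy of Hunter et al.~\cite{HMST} between dense patches and induced
subgraphs without four-cycles. Lemma~\ref{lem:clean} is related to the extremal
theory of ordered forests~\cite{PT}, in particular to the density-increment
method of Kor\'andi et al.~\cite{KTTW} and to bounds for geometric graphs without
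short self-intersecting paths~\cite{PPTT}. Gishboliner and Li~\cite{GL} recently
proved an almost linear bound for every acyclic ordered pattern. Our pattern
involves distances and directions as well as order, so we prove what we need
directly. The partition in Lemma~\ref{lem:parts} resembles an approximate Voronoi
diagram~\cite{HP,AryaM}. The fourth-order term behind Lemma~\ref{lem:forbidden}
is analogous to the curvature condition of Ma, Trudinger, and Wang~\cite{MTW} in
optimal transport.

\section{Conclusion}\label{sec:conclusion}

We have shown that exact DBSCAN in three dimensions can be computed with almost
linear work and polylogarithmic depth, and that unit-spherical emptiness
checking, bichromatic closest pairs, and Euclidean minimum spanning trees also
have almost linear algorithms in this dimension. We do not know whether
$n^\delta$ can be replaced by a polylogarithmic factor, or whether a practical
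algorithm can achieve similar bounds. It is also natural to ask whether
$\lceil d/2\rceil$ can be replaced by $\lfloor d/2\rfloor$ in the exponent for
every odd $d$. We have proved this only for $d=3$. For $d=5$ it would give the
exponent $4/3$, matching the reduction from Hopcroft's problem.

\appendix

\section{Proof of Lemma~\ref{lem:parts} in Section~\ref{sec:chains}}
\label{app:parts}

Let $\Gamma=100\Lambda$, and divide the directions in $\R^3$ into $O(\Gamma^2)$
classes of angular diameter at most $1/\Gamma$. Let $Z\subseteq X$ be a nonempty
set of size $O(K\log K)$ that meets every open ball containing more than $|X|/K$
points of $X$. Write $d(x)$ for the distance from $x$ to $Z$, and $Z(x)$ for the
set of points of $Z$ within distance $\Gamma d(x)$ of $x$. Fix a point $z_Y\in Y$
for each nonempty $Y\subseteq Z$. There are three kinds of parts.
\begin{itemize}[itemsep=0pt,topsep=2pt]
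\item Each point of $Z$ is a part by itself.
\item The points $x\notin Z$ with $\diam Z(x)\le d(x)/\Gamma$ are divided into
\defn{sectors}, according to the set $Y=Z(x)$ and the direction class of $x-z_Y$.
\item Every other point $x$ is assigned to the dyadic cube that contains it and
has side length in $(d(x)/(2\Gamma),d(x)/\Gamma]$. The points assigned to one
cube form a \defn{cube part}.
\end{itemize}

\myparagraph{Number and Size of the Parts}
There are $O(2^{|Z|}\Gamma^2)$ sectors. If $x$ is in a cube part, then $Z(x)$
contains two points whose distance is between $d(x)/\Gamma$ and $2\Gamma d(x)$.
Each pair of points of $Z$ accounts in this way for a number of cubes that
depends only on $\Gamma$. So the number of parts is bounded by a function $Q$ of
$K$.

We claim that each sector or cube part lies in the open ball with center $x$ and
radius $d(x)$, for one of its points $x$. This ball misses $Z$, so the part has
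at most $|X|/K$ points. The claim is clear for a cube part. For a sector with set
$Y$, write $z=z_Y$ and let $x$ be its point farthest from $z$. For any $y$ in the
sector, $\diam Y\le|y-z|/\Gamma$, and hence
\[ |x-y|\le|x-z|-|y-z|+|y-z|/\Gamma<|x-z|-|y-z|/\Gamma\le d(x). \]

\myparagraph{The View from a Point of $Z$}
Fix $z\in Z$, and call a sector a \defn{$z$-sector} if its set $Y$ contains $z$.
Every part $A$ that is not a $z$-sector satisfies
\begin{equation}\label{eq:small}
\diam A\le7|x-z|/\Gamma\qquad\text{for all }x\in A .
\end{equation}
For single points this is trivial, and for cube parts it follows from
$d(x)\le|x-z|$. In a sector with $z\notin Y$, every point $y$ has
$|y-z_Y|\le2d(y)<2|y-z|/\Gamma$. This gives $|y-z_Y|\le3|z_Y-z|/\Gamma$, and
\eqref{eq:small} follows.

Next, let $y$ and $y'$ lie in $z$-sectors with different sets $Y$ and $Y'$, say
with $z'\in Y'\setminus Y$. Then $|y-z|\le2d(y)$ and $|y-z'|>\Gamma d(y)$, so
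\[ |y'-z|\ge d(y')\ge\Gamma|z-z'|\ge\Gamma(\Gamma-2)d(y)\ge\Gamma|y-z| . \]
Also, the directions of $y-z$ and $y-z_Y$ differ by at most $2/\Gamma$. Thus any
five $z$-sectors with the same direction class form a chain with apex $z$.

\myparagraph{Finding a Chain}
Take any $C$ parts. By the last observation, we may assume that for each $z\in Z$
only $O(\Gamma^2)$ of them are $z$-sectors. Choose one point from each part.

A set of diameter $D$ can be split into $O(\Gamma^3)$ pieces of diameter at most
$D/(2\Gamma)$. Let $\ell$ be large in terms of $\Gamma$, and let $C$ be large in
terms of $\ell$. By repeatedly keeping the largest piece, we obtain sets of
chosen points $W_\ell\supset\dots\supset W_1$ with $|W_1|\ge2$ and
$\diam W_{i+1}\ge2\Gamma\diam W_i$. Take $x_0\in W_1$, and let $x_i$ be a point of
$W_i$ farthest from $x_0$. Then $x_1\neq x_0$ and
$|x_{i+1}-x_0|\ge\Gamma|x_i-x_0|$.

Let $z$ be a point of $Z$ nearest to $x_0$, and let $d=d(x_0)$. If
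$|x_i-x_0|<d/2$, then $d/2\le d(x_i)\le3d/2$ and $z\in Z(x_i)$. So $x_i$ lies in
a $z$-sector or in one of $O(\Gamma^3)$ cube parts. Consequently, all but
$O(\Gamma^3)$ of the points $x_i$ satisfy $|x_i-x_0|\ge\Gamma d/2$ and lie in
parts that are not $z$-sectors. Along this subsequence, the distances $|x_i-z|$
grow by a factor of at least $\Gamma/2$ at each step. Since $\ell$ is large, five
of the vectors $x_i-z$ lie in one direction class. By \eqref{eq:small}, their
parts form a chain with apex $z$. The constant $C$ depends only on $\Lambda$.
\qed

\section{Proof of Lemma~\ref{lem:forbidden} in Section~\ref{sec:chains}}
\label{app:forbidden}

Suppose that the configuration exists. Write $\xi=1/\Lambda$ and
$F_{ij}=F(v_i,q_j)$. All constants hidden by $O(\cdot)$ and $\Theta(\cdot)$ are
absolute, and an $O(\cdot)$ term may have either sign. Let $x_i=|p_i-z|$,
$x_*=|p_*-z|$, and $y_j=|q_j-z'|$. Put $f_i=x_i^2-\rho_i$ and $g_j=y_j^2$. By
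(ii), $f_3\ge2(p_3-z)\cdot(p_*-z)-x_*^2$. Using (i) and $\rho_i\ge0$, we get
\begin{equation}\label{eq:f}
f_0\le x_0^2,\qquad|f_1|\le3x_1^2,\qquad f_2\le x_2^2,\qquad
x_*x_3\le f_3\le x_3^2 .
\end{equation}

\myparagraph{Coordinates}
Since $F_{33}\le0<F_{30}$ and $0\le\rho_3\le4\xi^2$, the distance $H=|z'-z|$ is
$1+O(\xi)$. Let $e_3=(z'-z)/H$, and let $\theta$ and $\phi$ be the directions of
the two chains. The affine function
\[ F(v_3,q)-F(v_1,q)=f_3-f_1-2(p_3-p_1)\cdot(q-z) \]
is positive at $q_0$ and negative at $q_1$, so it vanishes at some $q$ between
them. There we have $q-z=e_3+O(\xi)$. Moreover, $p_3-p_1=x_3(\theta+O(\xi))$ and
$f_3-f_1=O(\xi x_3)$. Hence $\theta\cdot e_3=O(\xi)$. Similarly,
$F(v,q_3)-F(v,q_1)$ is an affine function of the center of $v$ that is positive
at $v_0$ and negative at $v_1$, and this gives $\phi\cdot e_3=O(\xi)$.

Given two lines in the plane $e_3^\perp$, we can choose an orthonormal basis of
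that plane whose first vector is within $45^\circ$ of the first line and whose
second vector is within $45^\circ$ of the second. So there is an orthonormal
basis $e_1,e_2,e_3$ with $\theta\cdot e_1\ge2/3$ and $\phi\cdot e_2\ge2/3$. In
this basis, write
\[ p_i=z+(s_i,a_i,u_i),\qquad q_j=z'+(b_j,t_j,-w_j). \]
Then $x_i/2\le s_i\le x_i$ and $y_j/2\le t_j\le y_j$, and
\begin{equation}\label{eq:F}
F_{ij}=f_i+g_j+H^2-1-2(s_ib_j+a_it_j)-2H(u_i+w_j)+2u_iw_j .
\end{equation}

\myparagraph{Second Differences}
Let
\[
\lambda=\frac{s_2-s_1}{s_3-s_1},\quad\lambda'=\frac{s_1-s_0}{s_3-s_0},\quad
\mu=\frac{t_2-t_1}{t_3-t_1},\quad\mu'=\frac{t_1-t_0}{t_3-t_0}.
\]
These are $\Theta(x_2/x_3)$, $\Theta(x_1/x_3)$, $\Theta(y_2/y_3)$, and
$\Theta(y_1/y_3)$, respectively. In particular, all four are $O(\xi)$, and
$\lambda'=O(\xi\lambda)$ and $\mu'=O(\xi\mu)$. For a quantity $X_i$ indexed by
the sites, define
\[ \sigma X=(1-\lambda)X_1+\lambda X_3-X_2,\qquad
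   \sigma'X=(1-\lambda')X_0+\lambda'X_3-X_1 . \]
Both operators annihilate constants and $s$. Define $\tau$ and $\tau'$ in the
same way on the index $j$, using $\mu$ and $\mu'$. They annihilate constants and
$t$.

By \eqref{eq:f}, we have $\lambda f_3=\Omega(\Lambda x_2^2)$ and
$\lambda'f_3=\Omega(\Lambda x_1^2)$. Hence $\sigma f\ge\lambda f_3/2$ and
$\sigma'f\le2\lambda'f_3$. Likewise $\tau g=\Theta(y_2y_3)$ and
$\tau'g=\Theta(y_1y_3)$, and both are positive. For an absolute constant $c_0$,
we therefore have
\begin{equation}\label{eq:gap}
\sigma f>0,\qquad\sigma'f\le c_0\xi\,\sigma f,\qquad
0<\tau'g\le c_0\xi\,\tau g .
\end{equation}

Let $A=\sigma u$, $A'=\sigma'u$, $B=\tau w$, and $B'=\tau'w$. Each is $O(\xi)$.
By \eqref{eq:F}, $\sigma\tau F=2AB$ and $\sigma'\tau'F=2A'B'$. Put
$\kappa=(1-\lambda)(1-\mu)$ and
\begin{equation}\label{eq:E}
E=\kappa\,\sigma'\tau'F-\sigma\tau F=2(\kappa A'B'-AB).
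\end{equation}

\myparagraph{Using the Signs}
When we expand $E$, the entry $F_{11}$ cancels, and we obtain
\begin{align*}
E={}&(1-\lambda)F_{12}+\lambda F_{32}+(1-\mu)F_{21}+\mu F_{23}\\
&+\kappa(1-\lambda')(1-\mu')F_{00}+\kappa(1-\lambda')\mu'F_{03}
 +\kappa\lambda'(1-\mu')F_{30}\\
&-F_{22}-\kappa(1-\lambda')F_{01}-\kappa(1-\mu')F_{10}
 -(\lambda\mu-\kappa\lambda'\mu')F_{33}\\
&-\bigl((1-\lambda)\mu+\kappa\mu'\bigr)F_{13}
 -\bigl(\lambda(1-\mu)+\kappa\lambda'\bigr)F_{31}.
\end{align*}
By (iii), each of the thirteen terms is nonnegative, and some are positive. So
$E>0$, and each of
\[
F_{00},\ F_{01},\ F_{10},\ F_{12},\ F_{21},\ F_{22},\quad
\mu F_{13},\ \mu F_{23},\ \mu'F_{03},\quad
\lambda F_{31},\ \lambda F_{32},\ \lambda'F_{30},\quad\lambda\mu F_{33}
\]
is $O(E)$. Expanding $\sigma'\tau'F=2A'B'$ now shows that $F_{11}=O(E+|A'B'|)$.

\myparagraph{Estimating the Four Factors}
For fixed $j$, equation \eqref{eq:F} gives
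$\sigma F_{\cdot j}=\sigma f-2t_j\,\sigma a-2(H-w_j)A$. We eliminate $\sigma a$
using $j=2$ and $j=3$. With $\nu=t_2/t_3=O(\mu)$,
\[
\sigma F_{\cdot2}-\nu\,\sigma F_{\cdot3}=(1-\nu)\,\sigma f-(2+O(\xi))A .
\]
The left side is $O(E)$ by the bounds above. Hence $A=\hat A+O(E)$, where
$\hat A=(\frac12+O(\xi))\,\sigma f$.

For $\sigma'$ we use $j=1$ and $j=3$, with $\nu'=t_1/t_3=O(\mu')$, and obtain
\[
\sigma'F_{\cdot1}-\nu'\,\sigma'F_{\cdot3}=(1-\nu')\,\sigma'f-(2+O(\xi))A' .
\]
The left side is $O(E+|A'B'|)=O(E)+O(\xi)A'$. Moving the last term to the right
gives $A'=\hat A'+O(E)$, where $\hat A'=(\frac12+O(\xi))\,\sigma'f$.

Equation \eqref{eq:F} and the list of bounds are symmetric in the two indices.
So we also have $B=\hat B+O(E)$ and $B'=\hat B'+O(E)$, where
$\hat B=(\frac12+O(\xi))\,\tau g$ and $\hat B'=(\frac12+O(\xi))\,\tau'g$.

\myparagraph{The Contradiction}
By \eqref{eq:E}, $E=O(\xi^2)$, so the four quantities with hats are $O(\xi)$.
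Substituting the estimates into \eqref{eq:E} gives
\[ E=2(\kappa\hat A'\hat B'-\hat A\hat B)+O(\xi E). \]
By \eqref{eq:gap}, the term in parentheses is negative when $\xi$ is small. Thus
$E\le O(\xi E)$. For large enough $\Lambda$, this contradicts $E>0$. \qed

\end{document}
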